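\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wh}{\widehat}
\newcommand{\hq}{/\!\!/}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}

\begin{document}

\title{Flat Sphere Bundles and Pontryagin Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Polynomials in the rational Pontryagin classes of flat smooth
$S^{2n}$-bundles are known to vanish above degree $4n$. It is shown
that they survive almost up to this bound: in degree $4k<4n$ the
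monomials in $p_1,\dots,p_{n-k}$ are linearly independent. In
particular, $p_1^{n-1}\ne0$.
\end{abstract}

\section{Introduction}

Which characteristic classes of a smooth sphere bundle are compatible
with a connection of zero curvature?

For the circle, the Euler class and all its powers can be nonzero
\cite{Mil,Mor}. Nariman \cite{N1}, answering a question of Haefliger,
extended this to all odd-dimensional spheres and to their Pontryagin
classes. He also observed that even-dimensional spheres behave
differently. For a flat $S^{2n}$-bundle, Bott's theorem \cite{Bott}
kills every Pontryagin polynomial of degree greater than $4n$. The
problem is to find out how much survives below this bound.

Lattices in Lie groups give nonzero classes up to degree $2n$.
Obstruction theory gives the same range, even if one assumes the
Haefliger--Thurston conjecture (see the end of Section~6). As far as
we know, no Pontryagin polynomial of degree greater than $2n$ has been
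shown to be nonzero on flat $S^{2n}$-bundles.

We prove that {\it for every $k<n$ the monomials of degree $4k$ in
$p_1,\dots,p_{n-k}$ are linearly independent on flat smooth
$S^{2n}$-bundles}. So nonzero classes exist in every degree $4k<4n$.
When $k$ is large and $n-k\ge\sqrt{k}\log k$, these monomials are
almost all the monomials of their degree. In this sense the bound
$4n$ is asymptotically sharp. We do not obtain the complete list of
relations. The top degree $4n$ remains undecided, and so, in degree
$4k$, does the ideal generated by the $p_i$ with $i>n-k$.

The proof starts from line bundles which are flat along the leaves of
a linear foliation of a torus. This model has an additional symmetry
group $\SL_m(\bQ)$. Its Euler class allows one to spread the model
over an $m$-sphere, and the larger group $\SL_{m+1}(\bQ)$ allows one
to extend it over the ball.

\section{Basic classes and a rational test}

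Cohomology has rational coefficients unless others are indicated. A
{\it $\bQ$-equivalence\/} is a map inducing an isomorphism in
rational homology. If $Y$ is simply connected, then $Y_\bQ$ denotes
its rationalization. By obstruction theory, a map into $Y_\bQ$
extends, up to homotopy, along any $\bQ$-equivalence of its source.

Let $q=2n$, let $G=\Diff_+(S^q)$ be the group of orientation
preserving $C^\infty$ diffeomorphisms, and let $G^\delta$ be the same
group made discrete. The space $BG^\delta$ classifies flat
$S^q$-bundles. For an oriented smooth $S^q$-bundle $\pi:E\to B$ with
vertical tangent bundle $T$ we put
\begin{equation}
p_i=\tfrac12\,\pi_!\big(e(T)\,p_i(T)\big)\in H^{4i}(B),
\qquad 1\le i\le n.
\label{pi}
\end{equation}
If $E=S(V)$ is the unit sphere bundle of a vector bundle, then
$T\oplus\bR=\pi^*V$, and so $p_i=p_i(V)$. In general, \eqref{pi} are
the topological Pontryagin classes of the fiberwise cone, and
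$\pi^*p_i=p_i(T)$ \cite[Lemma~4.1]{N1}.

In the flat case $T$ is the normal bundle of a foliation of
codimension $q$. Since $\pi^*$ is injective, Bott's theorem gives
\begin{equation}
P(p_1,\dots,p_n)=0\quad\text{in}\quad H^{4k}(BG^\delta)
\qquad\text{if}\quad k>n.
\label{bott}
\end{equation}

To go in the opposite direction, we follow \cite{N1} and look for
Haefliger structures on linear sphere bundles. Let $B\Gamma$ be the
classifying space of co-oriented smooth Haefliger structures of
codimension $q$ \cite{Hae}. Let $\nu:B\Gamma\to B\SO(q)$ be the
normal bundle map, made into a fibration, and let $X$ be its fiber.
Denote by $\cS$ the space of oriented bundle maps from $TS^q$ to the
normal bundle over $B\Gamma$. The group $G$ acts on $\cS$. Lifting
the classifying map $B\to BG$ to the Borel construction $\cS\hq G$
amounts to lifting $T:E\to B\SO(q)$ to $B\Gamma$.

We use two facts of the Mather--Thurston theory \cite{Th,Ma,Me1}; for
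the equivariant form of the second one see \cite{N2,N1}.

(a) The space $X$ is $(q+1)$-connected.

(b) The map $BG^\delta\to BG$ factors through a homology isomorphism
$BG^\delta\to\cS\hq G$.

Now let $B\Gamma'\to B\SO(q)$ be the homotopy pullback of
$B\Gamma_\bQ\to B\SO(q)_\bQ$. Its fiber is $X_\bQ$. Define $\cS'$ by
using $B\Gamma'$ in place of $B\Gamma$. Evaluation at a point of the
sphere gives homotopy fibrations
$$
\Omega^qX\to\cS\to X,\qquad \Omega^qX_\bQ\to\cS'\to X_\bQ .
$$
By (a), all these spaces are simply connected. By the five lemma,
$\pi_*(\cS)\otimes\bQ=\pi_*(\cS')$. Hence $\cS\hq G\to\cS'\hq G$ is a
$\bQ$-equivalence. By (b), a class on $BG$ which vanishes on
$BG^\delta$ also vanishes on $\cS'\hq G$.

The space $B\SO(q)_\bQ$ is a product of Eilenberg--Mac\,Lane spaces,
and a map into it is determined up to homotopy by the Euler and
Pontryagin classes. Therefore any map $E\to B\Gamma_\bQ$ with the
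same classes as $T$ provides a lift of $T$ to $B\Gamma'$, and so a
lift of $B\to BG$ to $\cS'\hq G$. We arrive at the following test.

\begin{lemma}\label{test}
Suppose that there is a map $\psi:E\to B\Gamma_\bQ$ such that
\begin{equation}
\psi^*e(\nu)=e(T),\qquad \psi^*p_i(\nu)=p_i(T)\quad\forall\,i.
\label{match}
\end{equation}
Then every class in $H^*(BG)$ which is nonzero for the bundle
$E\to B$ is nonzero in $H^*(BG^\delta)$.
\end{lemma}

\section{Zero curvature along leaves}

Fix an even number $m\ge2$ and a number $r\ge1$ with
$$
m+2r=q.
$$
For $t\in\bR^r$, let $\exp(2\pi i t)$ act on $\bC^r$ diagonally.

Consider the lattice $\Pi=\bZ^m\oplus\Hom(\bZ^m,\bZ^r)$ and the torus
$$
B=\big(\bR^m\times\Hom(\bR^m,\bR^r)\big)\big/\Pi
$$
with coordinates $(x,\eta)$. The action
\begin{equation}
(x,\eta,z)\mapsto\big(x+v,\ \eta+\xi,\ \exp(2\pi i\,\xi x)\,z\big),
\qquad (v,\xi)\in\Pi,\quad z\in\bC^r,
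\label{poin}
\end{equation}
defines a sum of Poincar\'e line bundles $W=L_1\oplus\dots\oplus L_r$
over $B$. The form $dz_j/z_j-2\pi i\sum_s\eta_{js}\,dx_s$ is
invariant under \eqref{poin}, and so it is a connection on $L_j$. Its
curvature shows that, up to sign, $c_1(L_j)$ equals
\begin{equation}
\ell_j=\sum_{s=1}^m d\eta_{js}\wedge dx_s .
\end{equation}
This curvature is zero along the leaves $x=\text{const}$. Thus $W$ is
a foliated bundle in the sense of \cite{KT}, over a foliation of
codimension $m$.

If $a_1+\dots+a_r\le m$, then the form
$\ell_1^{a_1}\cdots\ell_r^{a_r}$ is not zero. Indeed, choose disjoint
sets $I_j\subset\{1,\dots,m\}$ of sizes $a_j$. The term
$\prod_j\prod_{s\in I_j}d\eta_{js}\wedge dx_s$ occurs with the
coefficient $\prod a_j!$. Different monomials have different degrees
in the groups of variables $\eta_1,\dots,\eta_r$, and so they are
linearly independent in $H^*(B)$. Finally, $p_i(W)$ is the $i$th
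elementary symmetric function of $\ell_1^2,\dots,\ell_r^2$. This
proves the following.

\begin{lemma}\label{torus}
If $2k\le m$, then the monomials of degree $4k$ in
$p_1(W),\dots,p_r(W)$ are linearly independent in $H^{4k}(B)$.
\end{lemma}

We shall apply Lemma~\ref{test} to the $S^q$-bundle
\begin{equation}
E=S(\bR^{m+1}\oplus W)\to B.
\label{E}
\end{equation}
Along the subbundle $B\times S^m\subset E$ we have
$T=TS^m\oplus W$. So the $m$ transverse directions $x$ have to play
the role of $TS^m$. But on the torus they form a trivial bundle,
whereas $e(TS^m)\ne0$.

Where can this Euler class come from?

We take it from the symmetries of \eqref{poin}. For $d\ge2$, let
$\Lambda_d$ be the discrete group of transformations of
$\bR^d\times\bC^r$ of the form
\begin{equation}
(x,z)\mapsto\big(ax+v,\ \exp(2\pi i(\xi x+c))\,z\big),
\label{Lambda}
\end{equation}
where $a\in\SL_d(\bQ)$, $c\in(\bQ/\bZ)^r$, and $(v,\xi)$ belongs to
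$$
U_d=\bQ^d\oplus\Hom(\bQ^d,\bQ^r).
$$
There is a central extension\footnote{Rational entries are essential.
The rational Euler class of $\SL_d(\bZ)$ is zero \cite{Su}.}
\begin{equation}
0\to(\bQ/\bZ)^r\to\Lambda_d\to U_d\rtimes\SL_d(\bQ)\to1 .
\label{ext}
\end{equation}

Put
$$
A_d=\bR^d\hq\Lambda_d\simeq B\Lambda_d .
$$
This space carries two vector bundles. The first is the flat bundle
$F_d$ of rank $d$ coming from $B\SL_d(\bQ)$. The second is
$(\bR^d\times\bC^r)\hq\Lambda_d$, which we again denote by $W$.

We embed $\Lambda_m$ in $\Lambda_{m+1}$ as the transformations which
fix the last coordinate $x_{m+1}$ and do not otherwise involve it.
The inclusions $\Pi\subset\Lambda_m\subset\Lambda_{m+1}$, together
with $(x,\eta)\mapsto x\mapsto(x,0)$, give maps
\begin{equation}
B\overset{\beta}{\longrightarrow}A_m
\overset{\alpha}{\longrightarrow}A_{m+1}.
\end{equation}
Both of them pull $W$ back to $W$. Moreover,
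$\alpha^*F_{m+1}=F_m\oplus\bR$, and the composition of $\beta$ with
$A_m\to B\SL_m(\bQ)$ is null-homotopic.

\section{Rational symmetries and splitting}

The cohomology of $\SL_d(\bQ)$ is known from the work of Blasius,
Franke, and Grunewald \cite{BFG} and of Borel and Yang \cite{BY}. We
need it in the following form.\footnote{In \cite{BFG} the cohomology
of $S$-arithmetic groups, such as $\SL_d(\bZ[1/N])$, is computed with
coefficients in $V$. It agrees with the relative Lie algebra
cohomology in a range of degrees which tends to infinity with the
number of primes dividing $N$. One passes to the union $\SL_d(\bQ)$
as in \cite{BY}.}

\begin{theorem}[\cite{BFG,BY}]\label{BY}
Let $d\ge2$, and let $V$ be a finite-dimensional algebraic
representation of $\SL_d$ over $\bQ$. Then the natural map
$$
H^*\big(\mathfrak{sl}_d(\bR),\SO(d);V\otimes\bR\big)\to
H^*\big(\SL_d(\bQ);V\otimes\bR\big)
$$
is an isomorphism.
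\end{theorem}

If $V$ is irreducible and nontrivial, the left-hand side is zero,
since the Casimir operator acts on $V$ by a nonzero scalar. If $V$ is
trivial, the left-hand side is the cohomology of $\SU(d)/\SO(d)$, and
$e(F_d)$ corresponds to a nonzero multiple of the Euler class of the
canonical $\SO(d)$-bundle \cite{Du}. For odd $d$ this ring is an
exterior algebra on odd generators. For even $d$ it is such an
algebra tensored with $\bR[e]/(e^2)$, where $e$ is the Euler class
\cite{MT}.

The group $\SL_d(\bQ)$ is perfect. Let $K_d$ be the rationalization
of the plus construction of $B\SL_d(\bQ)$. By choosing rational
generators of the rings just described, we obtain homotopy
equivalences
\begin{equation}
K_m\simeq S^m_\bQ\times\prod K(\bQ,\text{odd}),\qquad
K_{m+1}\simeq\prod K(\bQ,\text{odd}),
\end{equation}
where the factor $S^m_\bQ$ corresponds to $e(F_m)$. Hence there is a
map
\begin{equation}
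\sigma:S^m\to K_m,\qquad \sigma^*e(F_m)=e(TS^m).
\label{sigma}
\end{equation}
It becomes null-homotopic in $K_{m+1}$, because $m$ is even and so
$\pi_m(K_{m+1})=0$.

Now we have to combine the torus $\beta$ and the sphere $\sigma$ into
a map of their product. Let
$$
R_d=\Big(\bigwedge\nolimits^{\!*}U_d^*\Big)^{\SL_d}
$$
be the algebra of invariant constant forms on $U_d$, with zero
differential. It has no elements of degree one.

The group $\Delta_d=U_d\rtimes\SL_d(\bQ)$ acts affinely on $U_d$ and
preserves these forms. A simplex $(g_0,\dots,g_j)$ of the standard
model of $E\Delta_d$ determines the affine simplex in
$U_d\otimes\bR$ with the rational vertices
$g_0\cdot0,\dots,g_j\cdot0$. Pulling forms back to these simplices,
we get a homomorphism of differential algebras
\begin{equation}
R_d\to A_{PL}(B\Delta_d)
\label{forms}
\end{equation}
into the rational polynomial forms. It commutes with the restriction
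from $d=m+1$ to $d=m$. On the subgroup $U_d$ it induces the inclusion
of $R_d$ in $H^*(U_d)=\bigwedge^*U_d^*$.

The representations $\bigwedge^jU_d^*$ are completely reducible. By
Theorem~\ref{BY}, the second page of the Hochschild--Serre spectral
sequence of $\Delta_d$ is $H^*(\SL_d(\bQ))\otimes R_d$. By
\eqref{forms}, the classes of $R_d$ extend to $\Delta_d$, and so the
sequence degenerates. The kernel in \eqref{ext} is an abelian torsion
group and does not affect rational cohomology. Thus multiplication
gives an isomorphism
\begin{equation}
H^*(\SL_d(\bQ))\otimes R_d\cong H^*(A_d).
\label{split}
\end{equation}

Let $\Phi_d$ be the spatial realization of a minimal model of $R_d$
\cite{BG}. It is a simply connected rational space with cohomology
$R_d$. The homomorphism \eqref{forms} determines a map
$\varphi_d:A_d\to\Phi_d$. By \eqref{split}, the resulting map
$$
\iota_d:A_d\to\wh A_d=K_d\times\Phi_d
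$$
is a $\bQ$-equivalence. We use it to identify the cohomology of these
two spaces.

The restriction $R_{m+1}\to R_m$ lifts, up to homotopy, to the
minimal models and gives a map $\Phi_m\to\Phi_{m+1}$. Let $\wh\alpha$
be its product with $K_m\to K_{m+1}$. Since \eqref{forms} commutes
with restriction, $\wh\alpha\,\iota_m\simeq\iota_{m+1}\alpha$. So
{\it rationally the spaces $A_d$ are products, and $\alpha$ is a
product of maps}.

Define
$$
f:B\times S^m\to\wh A_m,\qquad
f(b,s)=\big(\sigma(s),\,\varphi_m\beta(b)\big).
$$
The $K_{m+1}$-components of $\wh\alpha f$ and of
$\iota_{m+1}\alpha\beta$ are both null-homotopic. Their
$\Phi_{m+1}$-components are both homotopic to
$\varphi_{m+1}\alpha\beta(b)$. Together with \eqref{sigma}, this
gives what we need.

\begin{lemma}\label{square}
{\rm(i)} The diagram
\begin{equation}
\begin{array}{ccccc}
B\times S^m&\overset{f}{\longrightarrow}&\wh A_m&
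\overset{\iota_m}{\longleftarrow}&A_m\\[3pt]
\big\downarrow&&\big\downarrow\rlap{$\scriptstyle\wh\alpha$}&&
\big\downarrow\rlap{$\scriptstyle\alpha$}\\[3pt]
B&\overset{g}{\longrightarrow}&\wh A_{m+1}&
\overset{\iota_{m+1}}{\longleftarrow}&A_{m+1}
\end{array}
\label{diag}
\end{equation}
commutes up to homotopy. Here $g=\iota_{m+1}\alpha\beta$, and the
left arrow is the projection.

{\rm(ii)} One has $f^*e(F_m)=e(TS^m)$.
\end{lemma}

\section{Gluing of two transverse geometries}

If a discrete group $\Lambda$ acts on a $q$-manifold $N$ and
preserves its orientation, then $N\hq\Lambda$ carries a co-oriented
Haefliger structure with normal bundle $TN\hq\Lambda$. Equivariant
local diffeomorphisms respect these structures. We take
$$
N_0=\bR^m\times\bC^r,\qquad
N_{01}=\bR^m\times(\bC^r\setminus0),\qquad
N_1=\bR^{m+1}\times S^{2r-1}.
$$
The group $\Lambda_m$ acts on $N_0$ and $N_{01}$, and the group
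$\Lambda_{m+1}$ acts on $N_1$, by formula \eqref{Lambda}. The map
\begin{equation}
\theta:N_{01}\to N_1,\qquad
\theta(x,z)=\big((x,\log|z|),\ z/|z|\big),
\end{equation}
is a $\Lambda_m$-equivariant diffeomorphism, and we orient $N_1$ by
means of it. Thus {\it away from $z=0$ the radius becomes one more
affine coordinate, and the symmetry group grows}.

Let $Z$ be the double mapping cylinder of
$$
N_0\hq\Lambda_m\longleftarrow N_{01}\hq\Lambda_m
\overset{\theta}{\longrightarrow}N_1\hq\Lambda_{m+1}.
$$
The three Haefliger structures glue together. We obtain a map
$Z\to B\Gamma$, whose normal bundle $\nu$ is glued by the
differential of $\theta$.

After retracting $N_0$ to $|z|\le1$ and $N_{01}$ to $|z|=1$, we can
describe $Z$ by a general construction. Let $\gamma:Y_0\to Y_1$ be a
map, and let $W$ be a Hermitian bundle of complex rank $r$ over
$Y_1$. Denote by $J(\gamma,W)$ the double mapping cylinder of
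\begin{equation}
D(\gamma^*W)\longleftarrow S(\gamma^*W)\longrightarrow S(W),
\end{equation}
where $D$ stands for the unit disc bundle. There is a projection
$\rho:J(\gamma,W)\to Y_1$. Multiplication by the Thom class, followed
by excision, defines a homomorphism
\begin{equation}
\begin{aligned}
\tau:\ H^j(Y_0)&\to H^{j+2r}\big(D(\gamma^*W),S(\gamma^*W)\big)\\
&\cong H^{j+2r}\big(J(\gamma,W),S(W)\big)
\to H^{j+2r}\big(J(\gamma,W)\big).
\end{aligned}
\label{tau}
\end{equation}
In this notation $Z=J(\alpha,W)$. The bundle \eqref{E} is the
fiberwise join of $S^m$ and $S(W)$, and so $E=J(B\times S^m\to B,W)$.

Let us compute the classes of $\nu$. Over the two ends of $Z$ we have
exact sequences
$$
0\to W\to\nu\to F_m\to0,\qquad
0\to W'\to\nu\to F_{m+1}\to0,
$$
where $W'=z^\perp$ is the vertical tangent bundle of $S(W)$. We split
them. The choice of splittings does not matter up to homotopy.

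Over the middle part, write $w\in W$ as $w=tz+w'$ with $t\in\bR$ and
$w'\in W'$. There $\nu$ has the filtration $W'\subset W\subset\nu$,
with the quotients $W'$, $\bR$, $F_m$. Up to a triangular
automorphism homotopic to the identity, the gluing map is
$(u,tz+w')\mapsto((u,t),w')$, where $u\in F_m$.

Now map $\nu\oplus\bR$ to $\rho^*(F_{m+1}\oplus W)$, over the first
and the second end respectively, by
$$
(u,w,s)\mapsto\big((u,s),w\big),\qquad
(\wh u,w',s)\mapsto(\wh u,\,w'-sz).
$$
Over the middle part these isomorphisms differ by the quarter turn
$(s,t)\mapsto(t,-s)$ of the trivial plane bundle spanned by
$\partial/\partial x_{m+1}$ and $z$. Performing this turn along the
cylinder, we get
\begin{equation}
\nu\oplus\bR\cong\rho^*(F_{m+1}\oplus W).
\end{equation}

For the Euler class, consider the vector field generating
$z\mapsto e^{it}z$. It is invariant under both groups and is
preserved by $\theta$. So it is a section of $\nu$. This section
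vanishes only at the centers of the discs, and over the disc bundle
it is the section $iz$ of the summand $W$ in $\nu=F_m\oplus W$. The
relative Euler class of $\nu$ with respect to it is therefore the
product of $e(F_m)$ and the Thom class of $W$.

The same vector field exists on $E$, where $T=TS^m\oplus W$ over the
disc bundle. Also $T\oplus\bR=\rho^*W\oplus\bR^{m+1}$. We summarize
these computations, writing $p$ for the total Pontryagin class.

\begin{lemma}\label{classes}
{\rm(i)} On $Z$ one has
$$
p(\nu)=\rho^*p(F_{m+1}\oplus W),\qquad e(\nu)=\tau\big(e(F_m)\big).
$$

{\rm(ii)} On $E$ one has
$$
p(T)=\rho^*p(W),\qquad e(T)=\tau\big(e(TS^m)\big).
$$
\end{lemma}

\section{Flat bundles with nonzero classes}

It remains to compare $E$ and $Z$ by means of the diagram
\eqref{diag}. Over $\wh A_{m+1}$ we have only the rational classes of
$W$, and not the bundle itself. But the construction $J$ depends
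rationally only on the Euler class of $W$.

Indeed, let $\gamma:Y_0\to Y_1$ and $\varepsilon:Y_1\to K(\bQ,2r)$ be
maps. Let $P_0\to Y_0$ and $P_1\to Y_1$ be the pullbacks of the path
fibration of $K(\bQ,2r)$. Denote by $J(\gamma,\varepsilon)$ the
double mapping cylinder of $Y_0\leftarrow P_0\to P_1$. The
fundamental class of $K(\bQ,2r)$ pulls back to a Thom class in
$H^{2r}(Y_0,P_0)$. So $\rho$ and $\tau$ are defined as before, and
they are natural for commutative squares over $K(\bQ,2r)$.

The fiber $K(\bQ,2r-1)$ is a rational homology sphere. The Gysin and
Mayer--Vietoris sequences show that a square whose two horizontal
maps are $\bQ$-equivalences induces a $\bQ$-equivalence of the spaces
$J$.

If $\varepsilon$ represents $e(W)$, then the Thom class of $W$ gives
a null-homotopy of $\varepsilon$ over $S(W)$. This is a map
$S(W)\to P_1$ over $Y_1$ which preserves the Thom classes, and hence
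is a $\bQ$-equivalence on the fibers. It induces a $\bQ$-equivalence
$J(\gamma,W)\to J(\gamma,\varepsilon)$ compatible with $\rho$ and
$\tau$.

Let us replace $\wh\alpha$ by a fibration and deform $f$ and
$\iota_m$ so that \eqref{diag} commutes strictly. Choose
$\varepsilon:\wh A_{m+1}\to K(\bQ,2r)$ representing $e(W)$. We obtain
maps
\begin{equation}
E\longrightarrow J(\wh\alpha,\varepsilon)\longleftarrow Z,
\label{zig}
\end{equation}
compatible with $\rho$ and $\tau$, of which the second is a
$\bQ$-equivalence. Therefore the map $Z\to B\Gamma\to B\Gamma_\bQ$
extends to the middle space. Let
$$
\psi:E\to B\Gamma_\bQ
$$
be the composition of this extension with the first map in
\eqref{zig}.

The bundle $F_{m+1}$ becomes trivial over $B$. So Lemmas~\ref{square}
and~\ref{classes} give
\begin{align*}
\psi^*p(\nu)&=\rho^*g^*p(F_{m+1}\oplus W)=\rho^*p(W)=p(T),\\
\psi^*e(\nu)&=\tau\big(f^*e(F_m)\big)=\tau\big(e(TS^m)\big)=e(T).
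\end{align*}
These are the conditions \eqref{match}. The classes \eqref{pi} of the
bundle $E$ are $p_i(W)$. We now take
$$
m=2k,\qquad r=n-k
$$
and combine Lemmas~\ref{test} and~\ref{torus}. This proves our main
result.

\begin{theorem}\label{main}
Let $1\le k\le n-1$, and let $P\in\bQ[p_1,\dots,p_n]$ be homogeneous
of degree $4k$, where $\deg p_i=4i$. If
\begin{equation}
P(p_1,\dots,p_{n-k},0,\dots,0)\ne0,
\label{cond}
\end{equation}
then $P$ is nonzero in $H^{4k}\big(B\Diff_+(S^{2n})^\delta;\bQ\big)$.
In particular, the monomials of degree $4k$ in $p_1,\dots,p_{n-k}$
are linearly independent there.
\end{theorem}

Rational homology is spanned by the images of closed oriented
manifolds. Hence, under condition \eqref{cond}, there is a flat
smooth $S^{2n}$-bundle over a closed oriented $4k$-manifold whose
characteristic number $P$ is not zero.

Monomials of degree $4k$ correspond to partitions of $k$, and those
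in Theorem~\ref{main} correspond to partitions with all parts at most
$n-k$. By the theorem of Erd\H os and Lehner \cite{EL}, the
proportion of partitions of $k$ having a part greater than
$\sqrt k\log k$ tends to zero as $k\to\infty$. Recalling
\eqref{bott}, we can state the following.

\begin{corollary}
In the ring $H^*\big(B\Diff_+(S^{2n})^\delta;\bQ\big)$, $n\ge2$,

{\rm(i)} $p_1^{n-1}\ne0$, whereas $p_1^{n+1}=0${\rm;}

{\rm(ii)} the Pontryagin classes satisfy no relation of degree at
most $2n${\rm;}

{\rm(iii)} if $k\to\infty$ and $n\ge k+\sqrt k\log k$, then the
Pontryagin polynomials of degree $4k$ span a space whose dimension is
asymptotic to the number of all partitions of $k$.
\end{corollary}

Let us compare this with other approaches. The argument of \cite{N1}
uses a free circle action on the fiber, and there is none on
$S^{2n}$. Our circle action has the fixed set $S^m$, and
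Sections~3--5 supply the Haefliger structure along this set.

Lattices acting on the boundaries of symmetric spaces give flat
sphere bundles with nonzero Pontryagin classes; see \cite{Ts}. For
instance, a cocompact lattice in $\SU(n,1)$ acts on the double of the
complex ball, and this action can be made smooth \cite{Pa}. The base
has dimension $2n$, and so nothing is detected above degree $2n$.

The Haefliger--Thurston conjecture asserts that $X$ is
$2q$-connected; see \cite[Section~9]{NY} and the preprint \cite{Me2}.
It would make $\cS$ a $q$-connected space, and this connectivity
gives statement (ii) of the corollary, but nothing in higher degrees.

The bundles of Theorem~\ref{main} are not explicit, since they come
from the Mather--Thurston theorem. By the recent results of Maruyama
\cite{Mar}, their holonomy can be neither amenable nor volume
preserving.

\section{Normal bundles of analytic Haefliger structures}

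The groups \eqref{Lambda} also give information about the
characteristic ring of the normal bundle itself. Bott's theorem
bounds the degree of a Pontryagin polynomial $P(\nu)$ by $2q$, but it
allows the products $e(\nu)P(\nu)$ up to degree $3q$.

Keep $m=2k$ and $r=n-k$. Let $\Lambda_m$ act on
$\bR^m\times(S^2)^r$, where each factor $\bC$ in \eqref{Lambda} is
replaced by a round sphere rotating about its axis. This action is
real analytic and preserves the volume. Its Borel construction is a
bundle $\pi$ over $A_m$, namely, the fiber product of the bundles
$S(L_j\oplus\bR)$.

The normal bundle $\nu$ is the sum of $\pi^*F_m$ and the $r$ vertical
plane bundles. It is stably isomorphic to $\pi^*(F_m\oplus W)$. Hence
$$
\pi_!\big(e(\nu)P(\nu)\big)=2^r\,e(F_m)\,P(F_m\oplus W).
$$
By Lemma~\ref{square}, the pullback of this class under $f$ is
$2^r\,e(TS^m)\,P(W)\in H^*(B\times S^m)$. Under condition
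\eqref{cond} it is nonzero, by Lemma~\ref{torus}.

\begin{theorem}
Let $q=2n$ and $1\le k\le n-1$, and let $P$ be a homogeneous
Pontryagin polynomial of degree $4k$ satisfying \eqref{cond}. Then
the class $e\cdot P$ is nonzero on the classifying space of real
analytic volume preserving Haefliger structures of codimension $q$,
and therefore on $B\Gamma$. In particular, the class $e\,p_1^{n-1}$,
of degree $3q-4$, is nonzero.
\end{theorem}

\end{document}
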